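\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hr}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\Ca}{\mathbb C\mathrm a}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
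\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Global rigidity of distance spheres]{Global rigidity of distance spheres in noncompact symmetric spaces of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that distance spheres are the only closed embedded hypersurfaces of constant mean curvature in complex and quaternionic hyperbolic spaces of sufficiently large dimension. In the finitely many remaining noncompact symmetric spaces of rank one, the same holds if the mean curvature exceeds a universal constant. We assume no stability, symmetry, convexity, or proximity to a sphere.
\end{abstract}

\maketitle

\section{Introduction}

The noncompact symmetric spaces of rank one with nonconstant curvature are the hyperbolic spaces $M=\K H^{n+1}$, $n\geq1$, where $\K\in\{\C,\Hr,\Ca\}$, and $n=1$ if $\K=\Ca$. We scale them so that $-4\leq\sec_M\leq-1$, and write
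\[
N=\dim M,\qquad k=\dim_\R\K-1\in\{1,3,7\}.
\]
Their distance spheres $S(r)$ have constant mean curvature (CMC). With the convention that mean curvature is the sum of the principal curvatures for the outward normal,
\begin{equation}\label{eq:H}
H(S(r))=(N-1)\coth r+k\tanh r,
\end{equation}
which decreases from $+\infty$ to $N-1+k$. Comparison with a circumscribed sphere shows that every closed embedded CMC hypersurface has the same mean curvature as exactly one $S(r)$. All hypersurfaces below are smooth and connected.

Bettiol, Lauret, and Piccione \cite{BLP} computed the Laplace spectrum of $S(r)$ and deduced, in their Theorem~B, that $S(r)\subset M$ is \emph{non-resonant}: embedded CMC spheres sufficiently $C^{2,\alpha}$-close to $S(r)$ are distance spheres. The corresponding global question is whether \emph{every} closed embedded CMC hypersurface in $M$ is a distance sphere, as Alexandrov \cite{Alexandrov} proved in $\R^N$ and in real hyperbolic space. Our first main result answers it for all but finitely many $M$.

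\begin{mainthm}\label{thm:A}
There is a universal constant $N_*$ such that, if $\dim M\geq N_*$, then every closed embedded CMC hypersurface in $M$ is a distance sphere.
\end{mainthm}

The second main result holds in every dimension, including for $\C H^2$ and $\Ca H^2$.

\begin{mainthm}\label{thm:B}
There is a universal constant $r_*>0$ such that, in every $M=\K H^{n+1}$, every closed embedded hypersurface with constant mean curvature $H\geq H(S(r_*))$ is a distance sphere.
\end{mainthm}

By \eqref{eq:H}, these two statements amount to one: there is a number $H_*$, independent of $M$, such that closed embedded hypersurfaces with constant mean curvature at least $H_*$ are distance spheres. The constants are effective, but we have not computed them. We do not settle the question when both $N<N_*$ and $H<H(S(r_*))$, see Remark~\ref{rem:open}.

The question is stated explicitly by Wang \cite{Wang}, who, extending work of Miquel \cite{Miquel}, answered it for Hopf hypersurfaces of $\C H^{n+1}$. A moving planes argument in $\C H^2$ was proposed in \cite{FFR}, but is incorrect, see its erratum and the discussion in \cite{BMM}. Recently, Kalaj \cite{Kalaj} proved that balls are the only isoperimetric regions in $M$, and that closed embedded \emph{stable} CMC hypersurfaces in $\C H^{n+1}$ are distance spheres. Those arguments use the second variation of area, so they do not apply to arbitrary critical points. To the best of our knowledge, Alexandrov's theorem was not previously known in any of the spaces $M$.

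The classical proofs rely on reflections in totally geodesic hypersurfaces, or on conformal vector fields and the umbilicity of spheres. None of these is available in $M$. We keep the plan of Reilly \cite{Reilly}, which is to solve a Dirichlet problem in the enclosed region and integrate a Bochner-type identity, and we use a convex weight, as Qiu and Xia \cite{QX} do in real hyperbolic space. Our normalization of the gradient is modelled on Weinberger's function $|\nabla u|^2-2u$ from \cite{Weinberger}, and our test vector field was suggested by the identity of Jerison and Lee \cite{JL} in CR geometry. The Dirichlet problem is quasilinear, and is designed so that the identity becomes a nonnegative quadratic form plus errors that have no dimensional factor. These errors are small if the mean curvature is large. If instead the dimension is large, they are absorbed using a transport equation whose damping rate is $N$.

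The paper is organized as follows. Section~\ref{sec:identity} contains the divergence identity and the algebraic properties of the test field. The Dirichlet problem is solved in Section~\ref{sec:dirichlet}, and the errors are estimated in Section~\ref{sec:estimates}. Theorems~\ref{thm:A} and~\ref{thm:B} are proven in Section~\ref{sec:rigidity}.

\section{A divergence identity}\label{sec:identity}

\subsection{Basic setting}
We write $(v\otimes w)e=\ip we v$, and regard $\nabla V$ as the endomorphism $e\mapsto\nabla_eV$. Inequalities between endomorphisms refer to their quadratic forms. For a tangent vector $v$, define symmetric endomorphisms $P_v$ and $L_v$ by
\[
R(e,v)v=-|v|^2e+\ip ve v-3P_ve,\qquad L_v=P_v+v\otimes v.
\]
Thus, $L_v$ is $|v|^2$ times the orthogonal projection onto the $\K$-line through $v$. The tensor $P$ is parallel and quadratic in $v$, and we denote its polarization by $P_{v,w}$. We have $P_vv=0$, $\tr P_v=k|v|^2$, and $\ip{P_vw}{w}=\ip{P_wv}{v}$. Consequently, $2P_{v,w}v=-P_vw$, and $\sum_iP_{e_i}=kI$ for an orthonormal basis $\{e_i\}$.

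We use the standard fact that any two vectors at a point of $M$ are tangent to a totally geodesic $\C H^2$. On its tangent space $(\C^2,J)$, we have $P_vw=\ip{Jv}{w}Jv$ and $L_{Jv}=L_v$. Since $\ip{L_cv}{v}=\ip{L_vc}{c}$, it follows that
\begin{equation}\label{eq:herm}
\ip{L_cJv}{Jw}=\ip{L_cv}{w}\qquad\text{for } v,w\in\C^2 \text{ and every tangent vector }c.
\end{equation}

The \emph{radial field} centered at $y\in M$ is $\nabla\log\cosh r=\tanh r\,\partial_r$, where $r=\dist(y,\cdot)$. Every tangent vector of norm less than $1$ is a value of a unique radial field. Given any vector field $z$, set
\begin{equation}\label{eq:B}
B=\nabla z-I-P_z+z\otimes z.
\end{equation}
The principal curvatures of $S(r)$ are $2\coth2r$ on the image of $P_{\partial_r}$ and $\coth r$ on its complement, so $B=0$ for radial fields.

\begin{proposition}\label{prop:identity}
Let $z$ and $V$ be vector fields, with $|z|<1$. Then
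\begin{equation}\label{eq:identity}
\dv\big(BV-(\tr B)V\big)=\tr\big((\nabla V+\cC_V)B\big)-\big(\dv V-\ip zV\big)\tr B,
\end{equation}
where $\cC_Ve=-2P_{z,e}V+\ip Ve z+2(k-1)\ip ze V$. Moreover, suppose $z=\tau\nu$ along a hypersurface $\Sigma$ with unit normal $\nu$ and mean curvature $(N-1)/\tau+k\tau$, where $\tau$ is constant. Then $BV-(\tr B)V$ is tangent to $\Sigma$.
\end{proposition}

\begin{proof}
Let $D_e=2P_{z,e}-z\otimes e-e\otimes z$. Differentiating \eqref{eq:B},
\[
(\nabla_vB)w-(\nabla_wB)v=R(v,w)z-D_{\nabla_vz}w+D_{\nabla_wz}v.
\]
If $\nabla z$ is replaced by $I+P_z-z\otimes z$, the right-hand side vanishes, as one sees by applying this formula to the radial field with the same value. Hence, it equals $-D_{Bv}w+D_{Bw}v$. Set $v=e_i$ and $w=V$, pair with $e_i$, and sum. Since $\tr D_e=2(k-1)\ip ze$, the result is $\tr(\cC_VB)+\ip zV\tr B$. This proves \eqref{eq:identity}.

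Along $\Sigma$, the endomorphism $B$ preserves $T\Sigma$, and its trace on $T\Sigma$ is $\tau H-(N-1)-k\tau^2=0$. The last claim follows.
\end{proof}

\subsection{The test field}
Fix $o\in M$, let $h=\cosh^2\dist(o,\cdot)$, and let $\kappa=\frac12\nabla\log h$ be the radial field centered at $o$. Set $\cS=I+L_\kappa$, so that $\nabla(h\kappa)=h\cS$. For $|z|<1$, define
\begin{equation}\label{eq:fields}
\begin{gathered}
x=|z|^2,\qquad m=1-\ip z\kappa,\qquad \eta=P_z\kappa,\qquad q=\ip z\kappa z+2\eta,\\
Y=\cS z-q,\qquad X=Y-\kappa,\qquad W=3(kX+\eta).
\end{gathered}
\end{equation}
Note that $\ip\eta z=0$.

\begin{notation}
If $E=E(z,\kappa)$ is a polynomial vector expression such as those above, $\partial E$ is its derivative with respect to $z$. Given a function $u$, set $\gamma=he^{(k+3)u}$. We denote by $\nabla^0E$ the value of $\gamma^{-1}\nabla(\gamma E)$ when $z=\nabla u$ is a radial field. It depends only on the values of $z$ and $\kappa$ at the point. By the chain rule, whenever $\nabla u=\lambda z$,
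\begin{equation}\label{eq:chain}
\gamma^{-1}\nabla(\gamma E)=\nabla^0E+(\partial E)B+(k+3)(\lambda-1)E\otimes z.
\end{equation}
Once a unit vector $e$ is chosen, we write $v_0=\ip ve$ and $v_1=P_ev$.
\end{notation}

With this notation, $\ip{L_ve}{e}=v_0^2+|v_1|^2$, and
\begin{equation}\label{eq:forms}
\begin{aligned}
\ip{(\partial\eta)e}{e}&=-\ip{z_1}{\kappa_1},\\
\ip{(\partial X)e}{e}&=m+\kappa_0^2+|\kappa_1|^2-z_0\kappa_0+2\ip{z_1}{\kappa_1},\\
\ip{\cC_Ve}{e}&=\ip{z_1}{V}+(2k-1)z_0V_0.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:model}
There is a skew-symmetric endomorphism $\Theta$ such that
\begin{equation}\label{eq:model}
\nabla^0X+\cC_X=W\otimes z+\Theta,\qquad \Theta z=-3(1-x)\eta.
\end{equation}
Moreover, $\tr\nabla^0X=\ip zX$, $\ \tr\nabla^0\eta=k\ip zX$, and $\nabla^0\kappa=\cS+(k+3)\kappa\otimes z$.
\end{lemma}

\begin{proof}
The last formula is immediate. Let $z=\nabla u$, with $u=\log\cosh r$, be the radial field centered at $y$. Denote by a prime the derivative along a geodesic with unit tangent $e$. This geodesic and $y$ lie in a totally geodesic $\C H^2$. There, set $b=\ip{z}{Je}$ and $\zeta=z_0+ib$. Then
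\[
z_1=ibe,\quad P_ze=-ibz,\quad L_ze=\bar\zeta z,\quad z'=e-\zeta z,\quad \zeta'=1-\zeta^2.
\]
It follows that
\begin{equation}\label{eq:ode}
\begin{aligned}
(e^{2u}z)'&=e^{2u}(I+L_z)e,\\
\big(e^{2u}(I+L_z)e\big)'&=e^{2u}(z+3z_0e-z_1),\\
(P_ze)'&=-3z_0P_ze-z_1-|z_1|^2z.
\end{aligned}
\end{equation}
The first two formulae also hold with $(h,\kappa)$ in place of $(e^{2u},z)$. Therefore, the field
\[
K:=(I+L_\kappa)z-(I+L_z)\kappa=X+\eta
\]
satisfies $\ip{he^{2u}K}{e}'=0$. In other words, $he^{2u}K$ is a Killing field, and
\begin{equation}\label{eq:K}
\ip{(\nabla^0K)e}{e}=(k+1)z_0K_0.
\end{equation}
Differentiating $\eta_0=\ip{\kappa}{P_ze}$ with \eqref{eq:ode}, we find
\[
\ip{(\nabla^0\eta)e}{e}=kz_0\eta_0+m|z_1|^2+\ip{L_\kappa e}{P_ze}-\ip{z_1}{\kappa_1}.
\]
By \eqref{eq:herm}, $\ip{L_\kappa e}{P_ze}=\ip{L_\kappa z}{z_1}$. Also, $P_zz_1=-z_0P_ze$, so
\[
\ip X{z_1}=m|z_1|^2+\ip{L_\kappa z}{z_1}-\ip{z_1}{\kappa_1}+2z_0\eta_0.
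\]
Hence,
\begin{equation}\label{eq:eta}
\ip{(\nabla^0\eta)e}{e}=\ip X{z_1}+(k-2)z_0\eta_0.
\end{equation}
Summing \eqref{eq:K} and \eqref{eq:eta} over an orthonormal basis gives the two traces. Together with \eqref{eq:forms}, they also give $\ip{(\nabla^0X+\cC_X)e}{e}=z_0W_0$, which is the first part of \eqref{eq:model}.

It remains to compute $\Theta z$. The covariant derivative of $he^{2u}K$ vanishes at $y$. Thus, along a geodesic issuing from $y$, there is a parallel field $E$ such that
\[
he^{2u}K=E^{\parallel}+\cosh r\,E^{\rm h}+\cosh 2r\,E^{\rm v}.
\]
Here, superscripts denote the components along $\partial_r$, along the complement of its $\K$-line, and along the image of $P_{\partial_r}$, respectively. Since $P_zL_\kappa z=0$, we have $P_zK=-(1+x)\eta$. As $x=\tanh^2r$, this yields
\[
h\eta=-xE^{\rm v},\qquad hX=(1-x)E^\parallel+\sqrt{1-x}\,E^{\rm h}+(1+2x)E^{\rm v}.
\]
Using $\nabla_zx=2x(1-x)$, we obtain
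\begin{align*}
(\nabla^0X)z&=(k+3)xX-2xX^\parallel-xX^{\rm h}-4(1-x)\eta,\\
\cC_Xz&=2(k-1)xX+xX^\parallel-2xX^{\rm v}.
\end{align*}
Since $xX^{\rm v}=-(1+2x)\eta$, their sum is $3kxX+(6x-3)\eta=xW-3(1-x)\eta$.
\end{proof}

Given $\vartheta\geq0.99$ with $\vartheta x\leq1$, define
\begin{equation}\label{eq:MN}
\cN=I-\vartheta z\otimes z,\qquad \cM=\partial X+\vartheta q\otimes z,\qquad \Pi=\vartheta L_z+L_\kappa.
\end{equation}
Then $0\leq\cN\leq I$ and $\tr\Pi\leq16$. Since $(\partial X)z=Y-q$, we also have
\begin{equation}\label{eq:M2}
\cM=(\partial X)\cN+\vartheta Y\otimes z.
\end{equation}

\begin{lemma}\label{lem:elliptic}
The inequality $\cM\geq\frac12(1-|\kappa|^2)I+\frac1{40}\Pi$ holds.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector. By \eqref{eq:forms},
\[
\ip{\cM e}{e}=1+|L_e\kappa|^2-\ip\kappa w,\qquad w=z+z_0e-2z_1-\vartheta z_0(z_0z+2P_ze).
\]
In a $\C^2$ containing $e$ and $z$, write $z=(a+ib)e+z_2$ with $L_ez_2=0$. Set $s=\vartheta a^2$ and $t=\vartheta b^2$, so $s+t\leq1$. Then
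\[
L_ew=\big(a(2-s-2t)-ib(1-s)\big)e,\qquad w-L_ew=(1-s+2i\vartheta ab)z_2.
\]

Suppose first that $\vartheta\geq1$, so that $a^2\leq s$, $b^2\leq t$, and $|z_2|^2\leq1-s-t$. Let
\[
D=s(2-s)+t(1-s)^2=1-(1-s)^2(1-t)\geq\tfrac12(s+t).
\]
Then $|L_ew|^2\leq2D$. Since $4t(1-s-t)\leq(1-s)^2$, we also have
\[
|w-L_ew|^2\leq(1-s-t)\big((1-s)^2+4st\big)\leq1-D.
\]
It follows that $\ip{\kappa}{w-L_ew}\leq\frac12(|\kappa|^2-|L_e\kappa|^2+1-D)$, and hence
\begin{align*}
\ip{\cM e}{e}-\tfrac12(1-|\kappa|^2)&\geq\tfrac12D+\tfrac32|L_e\kappa|^2-\sqrt{2D}\,|L_e\kappa|\\
&\geq\tfrac1{10}D+\tfrac14|L_e\kappa|^2\geq\tfrac1{20}\ip{\Pi e}{e}.
\end{align*}
If $0.99\leq\vartheta<1$, apply this with $\vartheta=1$. Restoring $\vartheta$ changes $\ip{\cM e}{e}$ by at most $\frac1{100}|a|(|a|+2|b|)\leq\frac1{50}(a^2+b^2)$, and $\frac1{20}-\frac1{50}>\frac1{40}$.
\end{proof}

\section{An auxiliary Dirichlet problem}\label{sec:dirichlet}

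From now on, $\Sigma$ is a closed embedded CMC hypersurface, $\Omega$ is the bounded domain it encloses, and $\nu$ is its outward normal. By \eqref{eq:H}, its mean curvature is
\[
H=(N-1)/\tau+k\tau
\]
for a unique $\tau\in(0,1)$. Except in the proof of Proposition~\ref{prop:exist}, all constants $C$ and symbols $O(\cdot)$ are \emph{universal}: they do not depend on $M$, on $\Sigma$, or on the parameter $\varepsilon$ below.

\subsection{Normalizing the gradient}
Fix, once and for all, two smooth functions:
\begin{enumerate}
\item a concave nondecreasing $\chi\leq3$ that is eventually constant, with $\chi(s)=s$ for $s\leq2$;
\item a nonincreasing $\psi\colon[0,\infty)\to[0,1]$ that equals a constant $\psi_0>0$ near $0$, vanishes on $[\frac12,\infty)$, and satisfies $|\psi'(s)|\leq s/100$.
\end{enumerate}
Given $0<\varepsilon<1$, for $u\leq0$ and $\lambda\geq0$ set $f=(1-\tau^2)(e^{-2u}-1)$ and
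\[
F(u,\lambda)=\chi(f)+\tau^2(1-e^{2u})\psi(\lambda)+\tau^2\varepsilon^2\psi(\lambda/\varepsilon)\in[0,5].
\]
To a function $u\leq0$ we associate $\lambda>0$, $z$, and $\varrho$ by
\begin{equation}\label{eq:lambda}
\tau^2\lambda^2=|\nabla u|^2+F(u,\lambda),\qquad z=\nabla u/\lambda,\qquad \varrho=\lambda-1.
\end{equation}
The function $\tau^2\lambda^2-F$ is negative at $\lambda=0$ and has positive derivative for $\lambda>0$. Hence, $\lambda$ is a well-defined smooth function of $(u,\nabla u)$, and $|z|\leq\tau$. Define also
\begin{equation}\label{eq:scalars}
\begin{gathered}
\vartheta^{-1}=\tau^2-\frac{F_\lambda}{2\lambda},\qquad \sigma=\vartheta^{-1}-x,\qquad \sigma_0=\tau^2-x=\frac F{\lambda^2},\\
\beta=-\tfrac12F_u,\qquad \alpha=\lambda(1-x)-\beta+(k+3)\lambda\varrho\sigma.
\end{gathered}
\end{equation}
We have $\tau^2\leq\vartheta^{-1}\leq1.01\,\tau^2$, so Lemma~\ref{lem:elliptic} applies. Moreover, $0\leq\sigma_0\leq\sigma$, with $\sigma=\sigma_0$ if $\lambda\geq\frac12$. Since $\sigma\leq C\tau^2$ and $\lambda^2\sigma\leq C$, we have $\lambda\sigma\leq C\tau$.

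\begin{lemma}\label{lem:alpha}
The following hold:
\begin{enumerate}
\item[(i)] $|\alpha-\varrho|\leq C\tau|\varrho|$;
\item[(ii)] $\lambda\,\big|\alpha-\varrho\big(1-\tau^2+(k+2)\sigma_0\big)\big|\leq C\varrho^2$;
\item[(iii)] $\alpha\varrho\geq0$, and there is a universal $\lambda_0>0$ such that $\alpha\varrho\geq\psi_0/4$ if $\lambda\leq\lambda_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\beta=\chi'(f)(1-\tau^2+f)+\tau^2e^{2u}\psi(\lambda)$. There are three cases.

If $\lambda\geq\frac12$ and $f\leq2$, then $\beta=1-\tau^2+\lambda^2\sigma$, so
\begin{equation}\label{eq:alphastd}
\alpha=\varrho\big(1-\tau^2+(k+2)\lambda\sigma\big).
\end{equation}
The claims follow from $\lambda\sigma\leq C\tau$.

If $f>2$, then $\tau\lambda\geq\sqrt2$, so $1\leq C\tau\varrho$ and $\lambda\leq C\varrho$. By concavity of $\chi$, we have $0\leq\beta\leq1-\tau^2+\lambda^2\sigma\leq C$. Thus, $\alpha$ exceeds the right-hand side of \eqref{eq:alphastd} by a number in $[0,C]$, and the claims follow again.

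If $\lambda<\frac12$, then $f\leq\tau^2\lambda^2$ and $\varrho<-\frac12$, and
\[
\alpha=\varrho(1-\tau^2)+\lambda\big(\sigma_0+(k+3)\varrho\sigma\big)-f-\tau^2e^{2u}\psi(\lambda).
\]
This gives (i) and (ii), and every summand is nonpositive. Choose $\lambda_0<\frac12$ with $\psi(\lambda_0)=\psi_0$ and $\lambda_0^2\leq\psi_0/2$. For $\lambda\leq\lambda_0$, the inequality $F\leq\tau^2\lambda^2$ forces $e^{2u}\geq\frac12$, so $-\alpha\geq\psi_0/2$.
\end{proof}

\subsection{The equation}
Define a symmetric endomorphism $T$ and a vector field $G$ by
\begin{align*}
T&=\nabla^2u-\lambda(I+P_z-z\otimes z)+(k+3)\lambda\varrho\,z\otimes z+\alpha I,\\
G&=\nabla\lambda+(k+3)\lambda\varrho\,z.
\end{align*}
Differentiating \eqref{eq:lambda} gives $\nabla\lambda=\vartheta\big((\nabla^2u)z-\beta z\big)$. By the definition of $\alpha$,
\begin{equation}\label{eq:GB}
G=\vartheta Tz,\qquad \lambda B=T-\alpha I-z\otimes G=\cN T-\alpha I.
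\end{equation}
Using \eqref{eq:M2}, set
\begin{equation}\label{eq:A}
\begin{gathered}
\cA:=\lambda(\partial X)B+Y\otimes G+\varrho\cS=\cM T+\cR,\qquad \cR:=\varrho\cS-\alpha\,\partial X,\\
\ell:=\lambda\tr B+\alpha=\tr(\cN T)-(N-1)\alpha.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:exist}
If $\varepsilon$ is sufficiently small, there is $u\in C^\infty(\overline\Omega)$ with $u\leq0$ such that
\begin{equation}\label{eq:pde}
\tr\cA+\ell=0\ \text{ in }\Omega,\qquad u=0\ \text{ and }\ z=\tau\nu\ \text{ on }\Sigma.
\end{equation}
\end{proposition}

\begin{proof}
Constants in this proof may depend on $M$ and $\Sigma$. The equation reads $\tr(\mathbf a\nabla^2u)=\mathbf b$, where $\mathbf a$ is the symmetric part of $\cM+\cN$, and
\[
\mathbf b=\lambda\tr\big(\mathbf a(I+P_z-z\otimes z)\big)-(k+3)\lambda\varrho\ip{\mathbf az}{z}-\varrho\tr\cS-\alpha(1-\vartheta xm).
\]
By Lemma~\ref{lem:elliptic}, $\frac1{40}I\leq\mathbf a\leq CI$. As $\lambda\to0$, we have $\alpha=-\beta+O(\lambda)$ and $0\leq\beta\leq1+\lambda^2$. Since $|1-\vartheta xm|\leq1$, this gives $\mathbf b\geq N-1-O(\lambda)$. Hence, there is $\lambda_1>0$, independent of $\varepsilon$, such that
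\begin{equation}\label{eq:bpos}
\mathbf b\geq1\quad\text{whenever }\lambda\leq\lambda_1.
\end{equation}
Assume $\varepsilon\leq\lambda_1/2$. Then $\mathbf b\geq1$ at $(u,\nabla u)=(0,0)$, where $\lambda\leq\varepsilon$. Extend the coefficients to $u>0$ by composing with a smooth truncation of $u$ that is the identity for $u\leq0$ and takes very small nonnegative values for $u>0$. By continuity, the equation remains uniformly elliptic, and $\mathbf b>0$ when $u\geq0$ and $\nabla u=0$.

In global coordinates $p\in\R^N$ on $M$, the equation is $\mathbf a^{ij}u_{ij}=\hat{\mathbf b}$, where $\hat{\mathbf b}$ includes the Christoffel terms. By the Leray--Schauder theorem in the form \cite[Thm.~13.8]{GT}, the Dirichlet problem is solvable if the solutions of
\[
\mathbf a^{ij}u_{ij}=s\hat{\mathbf b},\qquad u|_\Sigma=0,\qquad s\in[0,1],
\]
are uniformly bounded in $C^1(\overline\Omega)$. Such solutions satisfy $u\leq0$ by the maximum principle. Writing $\xi$ for the gradient variable,
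\[
\hat{\mathbf b}=-(k+3)\ip{\mathbf a\xi}{\xi}+O(1+|\xi|)\leq C(1+|\xi|).
\]
The usual exponential barriers therefore bound $u$ from below, and bound $|\nabla u|$ on $\Sigma$. For large $|\xi|$, we have $\tau\lambda=(|\xi|^2+\chi(f))^{1/2}$ and $\vartheta=\tau^{-2}$, so
\begin{gather*}
|\partial_p\mathbf a|+|\xi||\partial_\xi\mathbf a|+|\xi|^2|\partial_u\mathbf a|\leq C,\\
|\hat{\mathbf b}|+|\partial_p\hat{\mathbf b}|+|\xi||\partial_\xi\hat{\mathbf b}|\leq C|\xi|^2,\qquad|\partial_u\hat{\mathbf b}|\leq C|\xi|.
\end{gather*}
For uniformly elliptic equations with these growth conditions, $\sup_\Omega|\nabla u|$ is bounded in terms of $\sup_\Omega|u|$ and $\sup_\Sigma|\nabla u|$, see \cite[\S15.2]{GT}. Thus, a solution $u\leq0$ exists, and it is smooth up to $\Sigma$ by Schauder theory.

It remains to check that $z=\tau\nu$ on $\Sigma$. Let $\phi\in C^\infty(\overline\Omega)$ be positive in $\Omega$, with $\phi=0$ and $\partial_\nu\phi=-1$ on $\Sigma$. Suppose $u+\delta\phi$ has a positive maximum. At that point, $|u|+|\nabla u|\leq C\delta$ and $\tr(\mathbf a\nabla^2u)\leq C\delta$. If $\delta>0$ is small, independently of $\varepsilon$, then $\lambda\leq\lambda_1$ there, and this contradicts \eqref{eq:bpos}. Hence, $u\leq-\delta\phi$, so $\partial_\nu u\geq\delta$. If $\varepsilon<\delta$, then on $\Sigma$ we have $\lambda>\varepsilon$ and $F=0$, that is, $z=\tau\nu$.
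\end{proof}

\section{Pointwise estimates}\label{sec:estimates}

Fix a solution of \eqref{eq:pde}. For symmetric $A$, let $Q(A)=\tr(\cM A\cN A)$. Since $A\cN A$ is symmetric and $A\cN A\geq A\cN^2A\geq0$, Lemma~\ref{lem:elliptic} gives
\begin{equation}\label{eq:Q}
Q(A)\geq\tfrac12(1-|\kappa|^2)|\cN A|^2+\tfrac1{40}|\cN A\Pi^{1/2}|^2,
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm. Set
\[
T_0=T-\alpha I,\qquad \cQ=Q(T_0)+\ell^2+\varrho^2.
\]
By \eqref{eq:GB},
\begin{equation}\label{eq:BT0}
\lambda B=\cN T_0-\alpha\vartheta\,z\otimes z.
\end{equation}
The following notion keeps the dimension out of the error terms.

\begin{definition}
An endomorphism $\cE$ has \emph{size} at most $s$, with \emph{scalar part} $\mu$, if its operator norm and $|\mu|$ are at most $s$, and $|\ip{\cE e}{e}-\mu|\leq s\ip{\Pi e}{e}$ for all unit vectors~$e$.
\end{definition}

\begin{lemma}\label{lem:size}
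If $\cE$ has size at most $s$, with scalar part $\mu$, then
\[
|\tr\cE-N\mu|\leq16s,\qquad |\tr(\cE\,\lambda B)|\leq Cs\sqrt\cQ.
\]
Moreover:
\begin{enumerate}
\item[(i)] $\partial X$ and $\cM$ have size $O(1)$, with scalar part $m$;
\item[(ii)] $\partial X-\cS$, $\cM-\cS$, $\partial\eta$, $\cC_\kappa$, $X\otimes z$, and $\eta\otimes z$ have size $O(\tau)$;
\item[(iii)] $\cR$ has size $O(\tau|\varrho|)$, with scalar part $\varrho-m\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality follows from $\tr\Pi\leq16$. For the second, write
\[
\cE=\mu I+\Pi^{1/2}\cE_1\Pi^{1/2}+\cE_2,
\]
where $\cE_1$ is symmetric, $\cE_2$ is skew-symmetric, and both have operator norm at most $s$. The first summand contributes $\mu(\ell-\alpha)$. For the other two, use \eqref{eq:BT0}, whose last term contributes $O(s|\varrho|)$. We have
\[
|\tr(\Pi^{1/2}\cE_1\Pi^{1/2}\cN T_0)|\leq4s\,|\cN T_0\Pi^{1/2}|.
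\]
With $\hat z=\sqrt\vartheta\,z$, the vector $\cE_2\hat z$ is orthogonal to $\hat z$, so
\[
\tr(\cE_2\cN T_0)=-\ip{T_0\hat z}{\cE_2\hat z}=-\ip{\cN T_0\hat z}{\cE_2\hat z}.
\]
Both terms are $O(s\sqrt\cQ)$, by \eqref{eq:Q} and $\hat z\otimes\hat z\leq\Pi$.

For a unit vector $e$, let $\omega=\ip{\Pi e}{e}^{1/2}$. Then $z_0$ and $z_1$ are $O(\tau\omega)$, while $\kappa_0$, $\kappa_1$, and $X_0$ are $O(\omega)$. Also, $\eta_0$ and $q_0$ are $O(\tau^2\omega)$. Now (i) and (ii) follow from \eqref{eq:forms}. Finally, (iii) follows from Lemma~\ref{lem:alpha}(i), as $\cR=(\varrho-\alpha)\cS+\alpha(\cS-\partial X)$.
\end{proof}

Define
\begin{align*}
V&=\gamma(\lambda Y-\kappa)=\gamma(\lambda X+\varrho\kappa),\\
U&=\sigma_0W+3(1-x)\eta=3k(\tau^2-x)X+3(1+\tau^2-2x)\eta,\\
Z&=BV-(\tr B)V-\varrho\gamma U.
\end{align*}

\begin{proposition}\label{prop:main}
The field $Z$ is tangent to $\Sigma$, and
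\begin{equation}\label{eq:main}
\lambda\gamma^{-1}\dv Z=Q(T)+\ell^2+N\alpha(\varrho-m\alpha)+O\big(\tau|\varrho|\sqrt\cQ\big).
\end{equation}
\end{proposition}

\begin{proof}
On $\Sigma$, we have $\sigma_0=0$, so $\ip U\nu=0$. The first claim thus follows from Proposition~\ref{prop:identity}.

By \eqref{eq:chain} and the formula for $\nabla^0\kappa$, we have $\gamma^{-1}\nabla V=\cA+\lambda\nabla^0X$. Hence, \eqref{eq:identity} and Lemma~\ref{lem:model} give
\begin{equation}\label{eq:step1}
\begin{aligned}
\gamma^{-1}\dv\big(BV-(\tr B)V\big)={}&\tr(\cA B)-\tr\cA\,\tr B+\tr\big((W\otimes z+\Theta)\lambda B\big)\\
&+\varrho\tr\big((\cC_\kappa+\ip z\kappa I)B\big).
\end{aligned}
\end{equation}
From \eqref{eq:GB} and $\cN z=\vartheta\sigma z$, we get
\begin{equation}\label{eq:WG}
\tr\big((W\otimes z)\lambda B\big)=\sigma\ip WG-\alpha\ip zW,
\end{equation}
and $\tr(\Theta\lambda B)=-\ip{\Theta z}{G}=3(1-x)\ip\eta G$. The third term on the right of \eqref{eq:step1} therefore equals
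\[
\ip UG+(\sigma-\sigma_0)\ip WG-\alpha\ip zW.
\]
Next, radial fields satisfy $\nabla x=2(1-x)z$, so Lemma~\ref{lem:model} gives
\[
\tr\nabla^0U=(\sigma_0-1+\tau^2)\ip zW.
\]
Using \eqref{eq:chain} and $\ip zU=\sigma_0\ip zW$, we obtain
\[
\gamma^{-1}\dv(\varrho\gamma U)=\ip UG+\varrho\tr\big((\partial U)B\big)-\varrho\big(1-\tau^2+(k+2)\sigma_0\big)\ip zW.
\]
Subtracting this from \eqref{eq:step1} and multiplying by $\lambda$,
\begin{equation}\label{eq:step2}
\begin{aligned}
\lambda\gamma^{-1}\dv Z={}&\tr(\cA\,\lambda B)-(\ell-\alpha)\tr\cA\\
&+\varrho\tr(\cE\,\lambda B)+\lambda(\sigma-\sigma_0)\ip WG\\
&-\lambda\Big(\alpha-\varrho\big(1-\tau^2+(k+2)\sigma_0\big)\Big)\ip zW,
\end{aligned}
\end{equation}
where $\cE=\cC_\kappa+\ip z\kappa I-\partial U$.

We claim that the last three terms are $O(\tau|\varrho|\sqrt\cQ)$. Since
\[
\tfrac13\partial U=k\sigma_0\,\partial X-2kX\otimes z+(1+\tau^2-2x)\partial\eta-4\eta\otimes z,
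\]
the endomorphism $\cE$ has size $O(\tau)$, and Lemma~\ref{lem:size} handles the first. By \eqref{eq:WG} and the same lemma, $\sigma\ip WG=O(\tau\sqrt\cQ)$. This handles the second, because $0\leq\sigma-\sigma_0\leq\sigma$, and $\sigma=\sigma_0$ unless $\lambda<\frac12<|\varrho|$. The third is $O(\tau\varrho^2)$ by Lemma~\ref{lem:alpha}(ii).

Finally, by \eqref{eq:GB} and \eqref{eq:A},
\[
\tr(\cA\,\lambda B)=Q(T)+\tr(\cR\,\lambda B)+\alpha\tr\cR-\alpha\tr\cA.
\]
Since $\tr\cA=-\ell$, the first line of \eqref{eq:step2} equals $Q(T)+\ell^2+\tr(\cR\,\lambda B)+\alpha\tr\cR$. Lemma~\ref{lem:size}(iii) now gives \eqref{eq:main}.
\end{proof}

\section{Rigidity of distance spheres}\label{sec:rigidity}

Both main results are obtained by showing that $\cQ$ vanishes.

\begin{lemma}\label{lem:conclusion}
If $\cQ\equiv0$ in $\Omega$, then $\Sigma$ is a distance sphere.
\end{lemma}

\begin{proof}
We have $\varrho=0$, and hence $\alpha=0$. Since $|\kappa|<1$, it follows from \eqref{eq:Q} and \eqref{eq:BT0} that $B=0$. Along each curve in $\overline\Omega$, the equation $B=0$ is an ODE for $z$. Thus, $z$ coincides with the radial field that has the same value at one point. If $y$ is its center, then $\tanh\dist(y,\cdot)=|z|=\tau$ on $\Sigma$. Being a closed hypersurface contained in a distance sphere, $\Sigma$ is that sphere.
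\end{proof}

\subsection{Large mean curvature}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\tau$ is smaller than a universal constant, then $\cM\geq\frac12I$ by Lemma~\ref{lem:size}(ii), and $|\varrho|\leq2|\alpha|$ by Lemma~\ref{lem:alpha}(i). Therefore,
\[
Q(T)\geq\tfrac12|\cN T|^2\geq\frac{(\tr\cN T)^2}{2N}=\frac{\big(\ell+(N-1)\alpha\big)^2}{2N},
\]
so $N\alpha^2\leq C(Q(T)+\ell^2)$. Since $Q(T_0)\leq2Q(T)+2\alpha^2Q(I)$ and $Q(I)\leq CN$, we obtain
\[
\cQ+N\varrho^2\leq C\big(Q(T)+\ell^2\big).
\]
As $\varrho-m\alpha=O(\tau|\varrho|)$, Proposition~\ref{prop:main} yields
\[
\lambda\gamma^{-1}\dv Z\geq(1-C\tau)\big(Q(T)+\ell^2\big).
\]
Hence, there is a universal $\tau_*\in(0,1)$ such that $\lambda\gamma^{-1}\dv Z\geq\cQ/C$ if $\tau\leq\tau_*$. But $\int_\Omega\dv Z=0$, because $Z$ is tangent to $\Sigma$. So $\cQ\equiv0$, and Lemma~\ref{lem:conclusion} proves the theorem, with $\tanh r_*=\tau_*$.
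\end{proof}

\subsection{Large dimension}
When $\tau$ is not small, the errors in \eqref{eq:main} are absorbed by a second vector field, whose flux through $\Sigma$ has a favorable sign.

\begin{lemma}\label{lem:damping}
We have $\ip zY\geq\frac34x$, and
\[
-\lambda\gamma^{-1}\dv(\varrho^2\gamma Y)\geq\lambda\varrho^2(N-C+\tau^2\lambda)-C(1+\lambda)|\varrho|\sqrt\cQ.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:fields}, $\ip zY\geq x-x\ip z\kappa+\ip z\kappa^2\geq x-\frac14x^2\geq\frac34x$.

By \eqref{eq:A}, the equation $\tr\cA=-\ell$ reads $\ip YG+\varrho\tr\cS=-\ell-\tr((\partial X)\lambda B)$. Lemma~\ref{lem:size} turns this into a damped transport equation:
\[
\ip YG=-N\varrho+O(\sqrt\cQ).
\]
Furthermore, $\partial Y=\partial X$, and $\tr\nabla^0Y=N+O(1)$ by Lemma~\ref{lem:model}. Using \eqref{eq:chain} and the definition of $G$,
\begin{align*}
\gamma^{-1}\dv(\varrho^2\gamma Y)={}&2\varrho\ip YG-2(k+3)\lambda\varrho^2\ip zY\\
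&+\varrho^2\big(\tr\nabla^0Y+\tr((\partial X)B)+(k+3)\varrho\ip zY\big)\\
={}&-\varrho^2\big(N+(k+3)(\lambda+1)\ip zY\big)+O\big((|\varrho|+\varrho^2/\lambda)\sqrt\cQ\big).
\end{align*}
To conclude, multiply by $-\lambda$ and note that
\[
(k+3)(\lambda+1)\ip zY\geq\lambda x=\tau^2\lambda-\lambda\sigma_0\geq\tau^2\lambda-C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Theorem~\ref{thm:B}, we may assume $\tau\geq\tau_*$. Let $\cM_{\rm s}$ be the symmetric part of $\cM$. By \eqref{eq:BT0} and Lemma~\ref{lem:size}(i),
\begin{align*}
Q(T)&=Q(T_0)+2\alpha\tr(\cM_{\rm s}\cN T_0)+\alpha^2\tr(\cM\cN)\\
&=Q(T_0)+Nm\alpha^2+O\big(|\varrho|\sqrt\cQ\big).
\end{align*}
The term $Nm\alpha^2$ cancels in \eqref{eq:main}, and Young's inequality gives
\[
\lambda\gamma^{-1}\dv Z\geq\tfrac12\cQ+N\alpha\varrho-C\varrho^2.
\]
For $0<\delta\leq1$, let $Z_\delta=Z-\delta\varrho^2\gamma Y$. By Lemma~\ref{lem:damping} and Young's inequality, there is a universal $C_1\geq1$ such that
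\[
\lambda\gamma^{-1}\dv Z_\delta\geq\tfrac14\cQ+N\alpha\varrho+\varrho^2\Big(\delta\lambda(N-C_1)-C_1+\delta\lambda^2(\tau_*^2-C_1\delta)\Big).
\]
Take $\delta=\tau_*^2/C_1$, which eliminates the last summand, and let
\[
N_*=\max\left\{C_1+\frac{C_1}{\delta\lambda_0},\ \frac{4C_1}{\psi_0}\right\}.
\]
Suppose $N\geq N_*$, and apply Lemma~\ref{lem:alpha}(iii). Where $\lambda\geq\lambda_0$, both $N\alpha\varrho$ and the coefficient of $\varrho^2$ are nonnegative. Where $\lambda\leq\lambda_0$, that coefficient is at least $-C_1$, while $\varrho^2\leq1$ and $N\alpha\varrho\geq C_1$. Thus,
\[
\lambda\gamma^{-1}\dv Z_\delta\geq\tfrac14\cQ\quad\text{throughout }\Omega.
\]
On $\Sigma$, we have $\ip{Z_\delta}{\nu}=-\delta\varrho^2\gamma\ip zY/\tau\leq0$. The divergence theorem forces $\cQ\equiv0$, so $\Sigma$ is a distance sphere by Lemma~\ref{lem:conclusion}.
\end{proof}

\begin{remark}\label{rem:open}
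We expect the conclusion of Theorem~\ref{thm:A} to hold in every $\K H^{n+1}$, but have not proven it. What remains are finitely many spaces and, in each, a bounded interval of mean curvatures. Sections~\ref{sec:identity}--\ref{sec:estimates} hold without restriction on $N$ or $H$; the hypotheses are used only to absorb the error terms in the last step. In the remaining range, Theorems~\ref{thm:A} and~\ref{thm:B} do not supersede the local rigidity in \cite{BLP}, nor the results for Hopf and stable hypersurfaces in \cite{Wang,Kalaj}.
\end{remark}

\end{document}
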